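\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}

\title[The full Euler equations beyond BV]{Lipschitz metric and well-posedness beyond BV\\ for the full Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the one-dimensional non-isentropic Euler equations are well posed for a class of data of unbounded variation. The velocity and the pressure lie in $H^s$ with $s>1/2$, or in $C^\alpha$ with $\alpha>1/3$, and the entropy has bounded variation. Small compactly supported data generate global entropy solutions, which have bounded variation at every positive time. They are unique in a class of Glimm--Lax type and depend H\"older continuously on the data, with exponent close to one. Large data with continuous entropy generate local solutions. The proof uses a transport-type metric, built on a horizontal shift, in which the Lipschitz constant of the flow does not depend on the total variation.
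\end{abstract}

\maketitle

\section{Introduction}

A strictly hyperbolic system of conservation laws
\[
U_t+f(U)_x=0,\qquad U(0)=U_0,
\]
whose fields are genuinely nonlinear or linearly degenerate, is well posed for data of small total variation. Global solutions were constructed by Glimm \cite{G}, and by \cite{BC95,BLY} they satisfy
\begin{equation}\label{L1}
\|U(t)-V(t)\|_{L^1}\lesssim\|U_0-V_0\|_{L^1}.
\end{equation}
Whether this flow extends to data of unbounded variation is a long-standing question; see \cite{BMV}.

Apart from scalar laws and special systems such as those of Temple class, the positive answers concern two equations. Glimm and Lax \cite{GL} solved genuinely nonlinear $2\times2$ systems with small bounded data; see also \cite{BCM}. Glass \cite{Gl} constructed solutions of $2\times2$ systems with bounded $p$-variation. Bressan, Marconi and Vaidya \cite{BMV} proved uniqueness of Glimm--Lax solutions under a faster decay assumption, and Cheng, Faile and Krupa \cite{CFK} proved it for data in $H^s$, $s>0$. For three equations, resonant interactions can amplify oscillations of small amplitude \cite{JMR}, so no comparable general theory is expected.

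This paper treats the basic physical system of three equations, the Euler equations of gas dynamics in Lagrangian coordinates:
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(e+\tfrac12u^2\big)_t+(pu)_x=0.
\end{equation}
The internal energy $e(v,S)$ is a smooth function of the specific volume and the entropy, and $p=-e_v$. We assume $e_S>0$ and $p_v<0<p_{vv}$, as for every polytropic gas. We write
\[
U=(v,u,e+\tfrac12u^2),\qquad w=(u,p),
\]
so that a state is determined by $(w,S)$. An \emph{entropy solution} is a bounded weak solution, continuous in time with values in $L^1_{\rm loc}$, such that $S_t\ge0$ in distributions.

For \eqref{Euler}, the smallness of the variation was relaxed by Liu \cite{L} for nearly isothermal gases and by Temple and Young \cite{TY} for small amplitudes. Qu and Xin \cite{QX} obtained long lifespans for periodic data. These results all require data of locally bounded variation, and we know of no well-posedness theorem for \eqref{Euler} without that requirement.

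A formal example shows the two difficulties. Take a sound wave of amplitude $a$ and wavelength $\ell$ on an interval of length one. A perturbation of mass $m$ that crosses this wave displaces it by $O(m)$, and so changes it by about $ma/\ell$ in $L^1$. Thus the constant in \eqref{L1} grows with the variation $a/\ell$. Moreover, the wave breaks into $1/\ell$ shocks, which leave behind entropy waves of total variation about $a^3/\ell$. These do not decay, and they reflect every later sound wave. When $a=\ell^\alpha$ with $1/3<\alpha<1$, the quantity $a/\ell$ is large but $a^3/\ell$ is small.

\subsection{Main results}
Fix a constant state $U_*$. Let $\X$ be one of the spaces
\[
H^s(\R),\quad s>\tfrac12,\qquad\text{or}\qquad C^\alpha(\R),\quad\alpha>\tfrac13 .
\]

\begin{Theorem}\label{thm_exist}
There are constants $\delta_0,\kappa,C,M>0$ with the following property. Suppose that $U_0=U_*$ outside $[-1,1]$ and
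\[
\delta:=\|w_0-w_*\|_{\X}+\TV S_0\le\delta_0 .
\]
Then \eqref{Euler} has a global entropy solution with initial data $U_0$ such that, for all $t>0$ and $x\in\R$,
\begin{align}
\|U(t)-U_*\|_{L^\infty}+\TV S(t)&\le C\delta,\label{a}\\
\TV(U(t);[x,x+t])&\le M,\label{b}\\
\|U(t)-U_0\|_{L^\infty}+\TV(S(t)-S_0)&\le C\delta\,t^\kappa.\label{c}
\end{align}
It is the only entropy solution with these properties.
\end{Theorem}

The range $s>1/2$ is the whole subcritical range for the scaling $U(\lambda t,\lambda x)$. The range $\alpha>1/3$ includes Brownian paths. Uniqueness is a consequence of the following local statement, in which $\Lambda$ is twice the sound speed $\sqrt{-p_v}$ at $U_*$.

\begin{Theorem}\label{thm_unique}
Given $M,\kappa>0$ and $\theta\in(0,1)$, there is $\ep>0$ with the following property. Let $U,V$ be entropy solutions on a triangle with sections $\Delta_t=\{|x-x_0|<R-\Lambda t\}$. Suppose that for some $A$ and all $t>0$,
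\begin{gather*}
\|U(t)-U_*\|_{L^\infty(\Delta_t)}+\TV(S(t);\Delta_t)\le\ep,\qquad
\|U(t)-U_0\|_{L^1(\Delta_t)}\le At^\kappa,\\
\TV(U(t);J)\le M\quad\text{for all intervals }J\subset\Delta_t\text{ with }|J|\le t,
\end{gather*}
and that $V$ satisfies the same bounds. Then
\[
\|U(t)-V(t)\|_{L^1(\Delta_t)}\le C\|U_0-V_0\|^\theta_{L^1(\Delta_0)},\qquad C=C(M,\kappa,\theta,A,R).
\]
\end{Theorem}

Data of arbitrary size are treated, locally in time, in Corollary \ref{cor}.

\subsection{Structure of the article}
The starting point is the idea of Cai, G.~Chen, R.~M.~Chen and Shen \cite{CCCS} for the Novikov equation, which builds on \cite{BCh}. When a flow is badly behaved in its natural norm, one first moves one solution horizontally, in a way adapted to the characteristics. One then charges separately for this shift and for the remaining vertical change. The estimate is proved for regular solutions and extended by approximation. We carry out this plan in three steps.

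\medskip
\noindent\emph{Step 1: Metric for solutions of bounded variation} (Sections \ref{sec_pre}--\ref{sec_metric}).
Let $\D(M,\ep)$ be the set of functions that are constant near $-\infty$ and near $+\infty$ and satisfy
\[
\TV U\le M,\qquad \|U-U_*\|_{L^\infty}+\TV S\le\ep .
\]
For a bounded interval $J$ define
\begin{equation}\label{metric}
d_J(U,V)=\sup_{x,y\in J}\Big|\int_x^y(V-U)\Big|+\ep^{1/3}\|S(V)-S(U)\|_{L^1(J)}+\ep^{2/3}\|V-U\|_{L^1(J)} .
\end{equation}
The first term measures how much mass, momentum and energy must be transported across a point to turn $U$ into $V$. Our shift is a fixed linear combination of these amounts, chosen to cancel the displacement of each family of sound waves by the other. For $J=(a,b)$, put $J_t=(a+\Lambda t,b-\Lambda t)$.

\begin{Theorem}\label{thm_Lip}
For $M\ge1$ and $\ep\le\ep(M)$, front tracking approximations with data in $\D(M,\ep)$ converge to a flow $\Phi_t$ of entropy solutions, and
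\[
d_{J_t}(\Phi_t\bar U,\Phi_t\bar V)\le C\,d_J(\bar U,\bar V).
\]
The constant $C$ does not depend on $M$, $\ep$, $J$ or $t$.
\end{Theorem}

\noindent\emph{Step 2: Regularization of rough data} (Section \ref{sec_exist}).
The same shift gives a decay estimate for sound waves with a constant independent of $M$. We also show that $\Phi_t$ controls the oscillation of $w$ on short intervals, and that the variation of the entropy it produces is quadratic in this oscillation. Iteration over the times $K^k$, with $K$ large, proves Theorem \ref{thm_exist}.

\medskip
\noindent\emph{Step 3: Metric for general weak solutions} (Section \ref{sec_unique}).
Between times $t$ and $Kt$ the distance grows by a factor independent of $K$. The Lipschitz constant from time $\tau$ to time $1$ is therefore an arbitrarily small power of $1/\tau$, and Theorem \ref{thm_unique} follows.

\begin{Remark}
Deducing uniqueness from such a slowly growing Lipschitz constant is the strategy of \cite{BMV}. There the constant is obtained, for two equations, by comparison with a Temple system. We also borrow the averaged matrix method of Hu and LeFloch \cite{HL}, the spreading of characteristics from \cite{GL,BC98}, and the argument of Bressan and De Lellis \cite{BD}. Our shift is a change of coordinates of Euler--Lagrange type, as in \cite{W}. It is finite and explicit, so the tangent vectors and the transversality argument of \cite{CCCS} are not needed.
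\end{Remark}

\section{Preliminary results}\label{sec_pre}

Constants $C$ and $c$ depend only on the equation of state, on $U_*$ and on $\X$. Constants $C_M$ may also depend on $M$, and $\ep$ is always small in terms of $M$. Brackets $[\,\cdot\,]$ denote the right value minus the left value at a jump.

\subsection{Wave curves}
After a change of units and an affine change of $U$, we may assume that
\[
U_*=0,\quad f(0)=0,\quad Df(0)={\rm diag}(-\tfrac12,0,\tfrac12),\quad \partial_k\lambda_k(0)>0\quad(k=1,3).
\]
Here $\lambda_3=-\lambda_1=\sqrt{-p_v}$ and $\lambda_2=0$, and now $\Lambda=1$. The families $1$ and $3$ are called \emph{acoustic}. Put
\[
h(p,S)=\int_{p_*}^p\frac{dp'}{\lambda_3(p',S)},\qquad z_1=u-h,\qquad z_3=u+h .
\]
The signed strength of an acoustic $k$-wave is $\sigma=[z_k]$; it is negative for shocks. Shock and rarefaction curves have second order contact. So in the coordinates $y=(z_1,S,z_3)$,
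\begin{equation}\label{curve}
y^+=y^-+\sigma e_k+\min(\sigma,0)^3\,G_k(y^-,\sigma),\qquad k=1,3,
\end{equation}
with $G_k$ smooth. The strength of a contact is $\sigma=[S]$. Across a contact, $[w]=0$ and $[z_3]=-[z_1]=[h]=O(|U||\sigma|)$.

When two waves $\sigma,\sigma'$ interact, let $\Delta\sigma_k$ be the outgoing $k$-strength minus the sum of the incoming $k$-strengths. Then
\begin{equation}\label{inter}
\begin{aligned}
&\textstyle\sum_k|\Delta\sigma_k|\le C|\sigma\sigma'|(|\sigma|+|\sigma'|)&&\text{if both waves are acoustic},\\
&|\Delta\sigma_1|+|\Delta\sigma_3|\le C|\sigma\sigma'|,\quad|\Delta\sigma_2|\le C|\sigma|^3|\sigma'|&&\text{if $\sigma'$ is a contact}.
\end{aligned}
\end{equation}
The first line follows from \eqref{curve}, since the strengths in a Riemann problem are Lipschitz functions of the states. The second line is Glimm's estimate \cite{G}, together with \eqref{curve} and the fact that the total jump of $S$ is unchanged.

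\subsection{Front tracking}
We use the algorithm of \cite[Chapter 7]{B}, started from the values of $\bar U$ on a fine partition. We recall its rules.
\begin{itemize}
\item Fronts meet two at a time. Contacts are stationary, and acoustic fronts have speed errors $O(\nu)$.
\item Initial and newly created rarefactions are split into fans of fronts of strength at most $\nu$. Existing rarefaction fronts are not split, and two of the same family never meet.
\item The simplified solver is used if $|\sigma\sigma'|$ is below a threshold $\varrho$, or if one incoming front is non-physical. It has $\Delta\sigma_k=0$ and places the remaining jump in a non-physical front of speed $3/4$.
\end{itemize}
Below, $O(\nu)$ is a quantity bounded by a multiple of $\nu$. The multiple may depend on $M$, $\ep$ and the time interval, but not on the number of fronts.

A \emph{$k$-curve} is a polygonal curve $x=\gamma(t)$ with $|\dot\gamma-\lambda_k(0)|\le1/10$. A \emph{$k$-chain} is a sequence of $k$-fronts, each starting at the interaction point where the previous one ends.

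For $k=1,3$, the \emph{backward $k$-characteristic} from a point $P$ is defined as follows, together with the region of constancy of $U$ to which it belongs. Inside a region it has speed $\lambda_k(U)$. It crosses all fronts not of family $k$. When it reaches a $k$-front, it follows that front to its starting point without changing region. If its region closes at an interaction point, it continues in the outer region on the right provided that there are outgoing $k$-fronts and all of them lie on its left. Otherwise it continues in the outer region on the left.

Thus it never crosses a $k$-front, except for part of a new fan at the vertex of that fan. Two such characteristics may merge but do not cross. A backward $2$-characteristic is a vertical line.

\begin{Lemma}\label{lem_ft}
Let $\bar U\in\D(M,\ep)$ and $T>0$. If $\nu$ and then $\varrho$ are small, the approximation $U$ exists on $[0,T]$ and has the following properties. Here $\sigma_*$ is the largest absolute strength of an acoustic front up to the time considered.
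\begin{itemize}
\item[(i)] $|U|\le C\ep$ and $\TV U(t)\le C\min\{M,\ep^{-1/2}\TV\bar U\}+O(\nu)$. Rarefaction fronts have strength $O(\nu)$. The maximal strengths of the non-physical fronts add up to at most $\nu$.
\item[(ii)] The sum of $\sum_k|\Delta\sigma_k|$ over all interactions is at most $C_M\sqrt\ep$.
\item[(iii)] The $k$-chains can be given nonnegative weights so that $|\sigma|$ is the total weight of the chains containing the front $\sigma$. The sum of all weights is at most $C_M$ for $k=1,3$, and at most $C_M\ep$ for $k=2$.
\item[(iv)] $S(t,x)-S(0,x)=\Sigma(t,x)+O(\nu)$, where $\|\Sigma(t)\|_{L^\infty}+\TV\Sigma(t)\le C_M\sigma_*^2$. If $\zeta(t,x)$ is the strength of the contact at $(t,x)$, or zero if there is none, then
\[
\sum_x\sup_t\big|\zeta(t,x)-[S(0)](x)\big|\le C_M\sigma_*^2 .
\]
\item[(v)] Backward $k$-characteristics have speed $\lambda_k(U)+O(\nu)$. If the $3$-characteristic from $P$ reaches $t=0$ at $P_0$, then
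\begin{equation}\label{zchar}
\Big|z_3(P)-z_3(P_0)-\sum_{\text{\rm contacts crossed}}[h]\Big|\le C_M\ep\sigma_*+O(\nu).
\end{equation}
The same holds for $z_1$ along $1$-characteristics.
\end{itemize}
\end{Lemma}

\begin{proof}
We run the algorithm as long as $|U|\le A\ep$, where $A$ is a large constant fixed in Step 4. Until then, constants may depend on $A$.

\textbf{1.} Give the initial fronts order $1$. An outgoing front of an incoming family inherits the least incoming order of that family. Any other outgoing front has order one more than the larger incoming order. For a physical front of order $n$, put $\hat\sigma=2^n|\sigma|$ if it is acoustic, and $\hat\sigma=2^n\ep^{-1/2}|\sigma|$ if it is a contact. Let $\mathcal V=\sum\hat\sigma$, and let $\mathcal Q$ be the sum of $\hat\sigma\hat\sigma'$ over approaching pairs. The initial contacts have total strength at most $\ep+C_M\ep^2$. Hence $\mathcal V(0)\le C\min\{M,\ep^{-1/2}\TV\bar U\}$.

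By \eqref{inter}, at each interaction of physical fronts,
\[
\Delta\mathcal V\le C\sqrt\ep\,\hat\sigma\hat\sigma',\qquad
\Delta\mathcal Q\le-(1-C\sqrt\ep\,\mathcal V)\,\hat\sigma\hat\sigma' .
\]
By induction, $\mathcal V\le2\mathcal V(0)$ and $\sum\hat\sigma\hat\sigma'\le\mathcal V(0)^2$, the sum being over interactions. This gives (ii), and also $\sum|\Delta\sigma_2|\le C_M\ep$.

The $k$-fronts, weighted by $|\sigma|$, form a flow on a finite acyclic graph. Decompose this flow into paths, starting new paths only at $t=0$ and where the outgoing weight exceeds the incoming weight. The excess is at most $|\Delta\sigma_k|$, and (iii) follows. A $j$-chain meets a $k$-curve with $k\ne j$, or a non-physical front, at most once. Consequently,
\begin{equation}\label{touch}
\text{the $j$-fronts touching such a curve have total strength at most }
\begin{cases}C_M,&j=1,3,\\ C_M\ep,&j=2.\end{cases}
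\end{equation}

\textbf{2.} When a rarefaction front or a non-physical front crosses a physical front $\sigma'$ of another family, its strength is multiplied by at most $1+C|\sigma'|$. A rarefaction front that meets a shock of its own family is weakened. By \eqref{touch}, such fronts grow by a factor at most $C_M$ during their life.

The accurate solver is used at most $C_M/\varrho$ times. The counting argument of \cite[Section 7.3]{B} then shows that there are finitely many fronts and interactions. It also bounds the number of fronts of order at most $n$ by a number $N_n$ independent of $\varrho$. A non-physical front is born with strength at most $C|\sigma\sigma'|\le C\varrho$. Since $\sum\hat\sigma\hat\sigma'\le C_M$, the maximal non-physical strengths add up to at most $C_M(\varrho N_n+2^{-n})$. We choose $n$ and then $\varrho$ to make this at most $\nu$.

In particular every physical $k$-front, of speed $\dot x$, satisfies
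\begin{equation}\label{RH}
[f(U)]-\dot x[U]=O(\nu)|\sigma|,\qquad \lambda_k(U^+)-O(\nu)\le\dot x\le\lambda_k(U^-)+O(\nu).
\end{equation}

\textbf{3.} We claim that
\begin{equation}\label{cubic}
\sum_{\text{same family}}|\sigma\sigma'|(|\sigma|+|\sigma'|)\le C_M\sigma_*^2 .
\end{equation}
At a meeting of a shock and a rarefaction, the summand is at most $2\sigma_*^2\min(|\sigma|,|\sigma'|)$. These cancelled amounts add up to at most $C_M$, by (i) and (ii). For the other terms, let $\Gamma(t)\le C_M\sigma_*^2$ be the sum of $|\sigma|^3$ over the acoustic fronts. When two shocks merge,
\[
\Delta\Gamma\ge3|\sigma\sigma'|(|\sigma|+|\sigma'|)-C\sigma_*^2|\sigma\sigma'| .
\]
At any other interaction, $\Gamma$ decreases by at most $C\sigma_*^2$ times the sum of $|\sigma\sigma'|$ and the cancelled amount. Summing proves \eqref{cubic}.

Let $\Sigma(t,x)$ be the sum of $|[S]|$ over the shocks that pass through $x$ before time $t$. Then $S(t,x)-S(0,x)=\Sigma+O(\nu)$, and $\Sigma\le C_M\sigma_*^2$ by \eqref{touch}. At an interaction, compare the outgoing and incoming sums of $|[S]|$ in each acoustic family. By \eqref{curve} and \eqref{inter}, they differ by at most $C|\sigma\sigma'|(|\sigma|+|\sigma'|)$ if the incoming fronts belong to the same family, and by at most $C\sigma_*^2|\sigma\sigma'|$ otherwise. These differences add up to at most $C_M\sigma_*^2$. So do the values of $|[S]|$ on the shocks present at times $0$ and $t$. Together they bound the jumps of $\Sigma(t,\cdot)$ and the deviations of the contact strengths. This proves (iv).

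\textbf{4.} A backward characteristic can reach a $k$-front from the left only if $\lambda_k(U^-)\le\dot x$, and from the right only if $\lambda_k(U^+)\ge\dot x$. By \eqref{RH}, its speed is always $\lambda_k(U)+O(\nu)$.

Along a $3$-characteristic, $z_3$ changes at contacts, at non-physical fronts, and by $O(|\sigma|^3)$ at $1$-shocks. It also changes at the vertices of new $3$-fans. Such a fan has strength at most $C\sigma_*^2(|\sigma|+|\sigma'|)$ if it is created by two $1$-fronts, and at most $C\sigma_*|\sigma'|$ if it is created at a contact $\sigma'$. Now \eqref{touch} and $\sigma_*\le C\ep$ give \eqref{zchar}. The first family is treated in the same way.

Finally, $\sum|[h]|\le C_M\ep^2$ along a characteristic. So (iv) and (v) give $|U|\le C_1\ep+C_M\ep^2+O(\nu)\le2C_1\ep$, with $C_1$ independent of $A$. One more interaction increases the amplitude by at most a fixed factor. For $A$ large the bound $|U|\le A\ep$ is therefore never violated.
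\end{proof}

\subsection{The horizontal shift}
Given $\mathbf c\in\R^3$, a state $U$ and a speed $s$, put
\[
\tilde U=\frac{U}{1+\mathbf c\cdot U},\qquad \tilde f(\tilde U)=f(U)-(\mathbf c\cdot f(U))\tilde U,\qquad \tilde s=s+\mathbf c\cdot(sU-f(U)).
\]
Then
\begin{equation}\label{recip}
\tilde s\,\tilde U-\tilde f(\tilde U)=sU-f(U).
\end{equation}
Hence Rankine--Hugoniot pairs for $f$ with speed $s$ correspond to such pairs for $\tilde f$ with speed $\tilde s$. Letting the jump tend to zero, we see that the eigenvalues of $D\tilde f$ are $\tilde\lambda_k=\lambda_k+\mathbf c\cdot(\lambda_kU-f(U))$.

\begin{Lemma}\label{lem_shift}
One can choose $\mathbf c$ so that $\partial_1\partial_3\tilde f(0)=0$. Moreover $D\tilde f(0)=Df(0)$, and $\partial_k\tilde\lambda_k(0)>0$ for $k=1,3$.
\end{Lemma}

\begin{proof}
With the eigenvalues evaluated at $0$, Taylor expansion gives
\[
\tilde f_i(\tilde U)=f_i(\tilde U)+\tilde U_i\sum_j\mathbf c_j(\lambda_i-\lambda_j)\tilde U_j+O(|\tilde U|^3).
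\]
This proves the last two assertions, since $\partial_j\tilde\lambda_k(0)=\partial_j\partial_k\tilde f_k(0)$. Take $\mathbf c_2=0$. Choose $\mathbf c_3$ to cancel $\partial_1\partial_3f_1(0)$, and $\mathbf c_1$ to cancel $\partial_1\partial_3f_3(0)$.

It remains to show that $\partial_1\partial_3f_2(0)=0$. We have $\nabla S\,Df=0$, so $\nabla S(0)$ is a nonzero multiple of $e_2$. Differentiating this identity in the two possible orders gives, at $0$,
\[
\lambda_1\,\partial_1\partial_3S=-\nabla S\cdot\partial_1\partial_3f=\lambda_3\,\partial_1\partial_3S .
\]
Since $\lambda_1\neq\lambda_3$, all three terms vanish.
\end{proof}

For a front tracking approximation $U$ with value $U_-$ near $-\infty$, define
\begin{equation}\label{X}
\Pi_U(t,x)=xU_--tf(U_-)+\int_{-\infty}^x(U-U_-)\,dy,\qquad X_U=x+\mathbf c\cdot\Pi_U .
\end{equation}
Then $\partial_xX_U=1+O(\ep)$, and $\partial_t\Pi_U=-f(U)+O(\nu)$ by \eqref{RH}. Thus $X_U$ maps a curve of speed $s$ to a curve of speed $\tilde s+O(\nu)$. By \eqref{recip}, the function $\tilde U$ of the variables $(t,X_U)$ satisfies \eqref{RH} for the flux $\tilde f$. Its backward characteristics have speed $\tilde\lambda_k+O(\nu)$.

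\section{Metric for solutions of bounded variation}\label{sec_metric}

Let $U,V$ be two approximations from Lemma \ref{lem_ft} that vanish for large $|x|$. Put $W=\Pi_V-\Pi_U$ and
\[
m(t)=\|W(t)\|_{L^\infty},\qquad L_S(t)=\|S(V(t))-S(U(t))\|_{L^1},\qquad L(t)=\|V(t)-U(t)\|_{L^1}.
\]
The next estimate is triangular: up to factors of $\ep$, the large constant $C_M$ only couples each quantity to the preceding ones.

\begin{Lemma}\label{lem_key}
Up to errors $O(\nu)$,
\begin{equation}\label{key}
\begin{aligned}
m(t)&\le Cm(0)+C_M\ep L(0),\\
L_S(t)&\le CL_S(0)+C_M\big(m(0)+\ep L(0)\big),\\
L(t)&\le CL(0)+C_M\big(m(0)+L_S(0)\big).
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
\textbf{1. The shift.} At a fixed time, define $x'$ by $X_V(x')=X_U(x)$. The primitive of $\tilde V-\tilde U$ at the point $X_U(x)$ is $\tilde W=\Pi_V(x')-\Pi_U(x)$. Therefore
\[
x'-x=-\mathbf c\cdot\tilde W,\qquad|\tilde W-W(x)|\le C\ep|\tilde W|,\qquad\int|V(x')-V(x)|\,dx\le C_Mm .
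\]
So $m$ is comparable to its analogue in the shifted variables. The same holds for $L_S$ and $L$, up to errors $C_Mm$. Since $m\le L$, it suffices to prove \eqref{key} in the shifted variables.

We work in these variables and drop the tildes. After an arbitrarily small translation of $V$, the fronts of $U$ and $V$ meet only at isolated points.

\textbf{2. Characteristic components.} Let $a_i$ be the eigenvalues of $A=\int_0^1Df(U+\tau(V-U))\,d\tau$. Let $l_i=e_i+O(\ep)$ be its left eigenvectors, normalized by $l_i\cdot e_i=1$. Put
\[
q_i=l_i\cdot(V-U),\qquad \hat q_k=\sum_{j\ne k}|q_j|,\qquad L_i(t)=\|q_i(t)\|_{L^1}.
\]
Then $\sum L_i$ is comparable to $L$, and $L_2$ is comparable to $L_S$ up to $C\ep L$.

For fixed $U$, the $q_i$ are smooth coordinates for $V$. The curve $\hat q_k=0$ is the $k$-th Hugoniot curve, and on it $a_k$ is the speed of the jump. Hence
\begin{equation}\label{speed}
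a_k-\lambda_k(U)=\mu_kq_k+O(\hat q_k),\qquad c\le\mu_1,\mu_3\le C,\quad\mu_2=0 .
\end{equation}

Along a curve of speed $\dot x$, define the following one-sided quantities:
\[
F=f(V)-f(U)-\dot x(V-U),\qquad \phi_i=l_i\cdot F=q_i(a_i-\dot x).
\]
Along the curve we have $\dot W=-F+O(\nu)$. On a $k$-curve, $|\phi_j|$ is comparable to $|q_j|$ for $j\ne k$. It follows that
\begin{equation}\label{F}
\begin{gathered}
F_k=(1+O(\ep))\phi_k+O(\ep\hat q_k),\qquad c\,\hat q_k\le|F|\le C(\hat q_k+|F_k|),\\
|F_j|\le C|q_j|+C\ep|F|\quad(j\ne k).
\end{gathered}
\end{equation}
At a physical front, $[F]=O(\nu)|\sigma|$ by \eqref{RH}. At fronts, quantities without a superscript are left values. Exchanging $U$ and $V$ only changes the signs of $q_i$, $F$ and $W$, so we discuss the fronts of $U$ only.

\textbf{3. Balance of $|q_i|$.} Call a front \emph{$i$-compressive} if $a_i^->\dot x>a_i^+$, and \emph{$i$-expansive} if $a_i^-<\dot x<a_i^+$. Put $\eta_i=|\phi_i^+|+|\phi_i^-|$ at an expansive front, and $\eta_i=|[\phi_i]|$ at any other front. We have
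\[
\frac{d}{dt}L_i=\sum_{\rm fronts}\big[\,|q_i|(a_i-\dot x)\big].
\]
Each term is at most $\eta_i$, and at a compressive front it equals $-|\phi_i^+|-|\phi_i^-|$. Define, with time integrals over $[0,T]$,
\[
E_i=\int\sum_{\rm fronts}\eta_i\,dt,\qquad B_i=L_i(0)+E_i,\qquad B=B_1+B_2+B_3 .
\]
Then
\begin{equation}\label{diss}
L_i(t)\le B_i,\qquad\int\sum_{i\text{-compressive}}|\phi_i|\,dt\le B_i .
\end{equation}

Let $\gamma$ be a $k$-curve and $j\ne k$. Apply the same balance on the left of $\gamma$ if $j>k$, and on its right if $j<k$. This gives $\int_\gamma|q_j^\pm|\,dt\le CB_j$. Summing over chains, Lemma \ref{lem_ft}(iii) yields, for $j\ne k$,
\begin{equation}\label{trans}
\int\sum_{k\text{-fronts}}|\sigma||q_j|\,dt\le
\begin{cases}C_MB_j,&k=1,3,\\ C_M\ep B_j,&k=2.\end{cases}
\end{equation}

\textbf{4. The sources.} Non-physical fronts are never expansive, and contribute $O(\nu)$ to $E_i$. At a physical $k$-front,
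\begin{equation}\label{jump}
[\phi_i]=\sum_{j\ne i}[l_{ij}]F_j+O(\nu)|\sigma|,\qquad[l_{ij}]=O(\sigma).
\end{equation}

At a contact, \eqref{speed} gives $|a_2^\pm-\dot x|\le C\hat q_2^\pm+O(\nu)$. With \eqref{F}, this shows that $|F|$ and $|a_2^\pm-\dot x|$ are at most $C\hat q_2+O(\nu)$.

At an acoustic $k$-front, let $j$ be the other acoustic family. For $i\ne j$,
\[
l_{ij}=\frac{A_{ij}}{\lambda_i(0)-\lambda_j(0)}+O(|U|^2+|V|^2).
\]
By Lemma \ref{lem_shift}, $\partial_{U_k}l_{ij}$ vanishes at the origin. The components of $[U]$ other than the $k$-th are $O(\ep\sigma)$, so
\begin{equation}\label{gain}
[l_{ij}]=O(\ep\sigma).
\end{equation}
This gain is the purpose of the shift.

A $k$-front can be $i$-expansive only if $i=k$. A shock is not expansive, since $[a_k]$ has the sign of $\sigma$. At an expansive front with $q_k^+q_k^-\ge0$, we still have $\eta_k=|[\phi_k]|$. If instead $q_k^+q_k^-<0$, then $|q_k^\pm|\le C|\sigma|$. In that case $\eta_k\le C\sigma^2=O(\nu)|\sigma|$ for a rarefaction, and $\eta_k\le|\sigma|(C\hat q_2+O(\nu))$ for a contact.

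Combining these facts with \eqref{F}, we obtain, up to $O(\nu)|\sigma|$,
\begin{align*}
&\eta_2\le C|\sigma|(|F_k|+\ep\hat q_k),\qquad \eta_1+\eta_3\le C|\sigma|(|F_k|+|q_2|+\ep\hat q_k)&&\text{if }k=1,3,\\
&\eta_1+\eta_2+\eta_3\le C|\sigma|\hat q_2&&\text{if }k=2 .
\end{align*}
Put $Y=\int\sum_{k=1,3}\sum_{k\text{-fronts}}|\sigma||F_k|\,dt$. Then \eqref{trans} gives
\begin{equation}\label{E}
E_2\le CY+C_M\ep B+O(\nu),\qquad E_1+E_3\le CY+C_MB_2+C_M\ep B+O(\nu).
\end{equation}

\textbf{5. Estimate of $Y$.} Consider an acoustic $k$-front of $U$ that is not $k$-compressive. If $a_k^+\ge\dot x$, then $a_k^+-\lambda_k(U^+)\ge-O(\nu)$ by \eqref{RH}. By \eqref{speed}, $q_k^+\ge-C\hat q_k^+-O(\nu)$. Since $0\le a_k^+-\dot x\le C\ep$, we get
\[
\phi_k^+\ge-C\ep\hat q_k^+-O(\nu).
\]
If $a_k^-\le\dot x$, the same argument gives this bound for the left values. By \eqref{F}, every acoustic $k$-front of $U$ therefore satisfies
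\[
|F_k|\le F_k+C|\phi_k|\,\mathbf 1_{k\text{-compressive}}+C\ep(\hat q_k+|F_k|)+O(\nu).
\]

Let $\bar m=\sup_{t\le T}m(t)$. The integral of $F_k$ along a chain is minus an increment of $W_k$, up to $O(\nu)$. So the integral of $\sum|\sigma|F_k$ over the $k$-fronts of $U$ is at most $C_M\bar m+O(\nu)$. We bound the other terms by \eqref{diss}, \eqref{trans} and $|\sigma|\le C\ep$, and absorb $C\ep Y$. The result is
\begin{equation}\label{Y}
Y\le C_M(\bar m+\ep B)+O(\nu).
\end{equation}

\textbf{6. Estimate of $\bar m$.} Along a backward $k$-characteristic of $U$, for $k=1,2,3$, formula \eqref{speed} gives
\[
\phi_k=\mu_kq_k^2+O(\ep\hat q_k)+O(\nu)\ge-C\ep\hat q_k-O(\nu).
\]
Hence $\dot W_k\le C\ep\hat q_k+O(\nu)$, and $\int\hat q_k\,dt\le CB$ by Step 3. This bounds $W_k$ from above. The characteristics of $V$ bound it from below. Thus
\begin{equation}\label{m}
\bar m\le Cm(0)+C\ep B+O(\nu).
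\end{equation}

From \eqref{E}, \eqref{Y} and \eqref{m} we obtain, up to $O(\nu)$,
\[
B_2\le L_2(0)+C_M(m(0)+\ep B),\qquad B\le CL(0)+C_M(m(0)+L_2(0)+\ep B).
\]
For small $\ep$ the last term is absorbed. In particular $B\le C_ML(0)+O(\nu)$. Now \eqref{key} follows from \eqref{diss} and \eqref{m}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Lip}]
By \eqref{key}, $L(t)\le C_ML(0)+O(\nu)$. So the approximations of a compactly supported datum converge in $L^1$, and the limit is independent of all choices. Fronts have speed less than $1$. Hence approximations of two data that agree on $J$ can be chosen to agree on $J_t$, and convergence in $L^1_{\rm loc}$ follows for all data in $\D(M,\ep)$. The limit is an entropy solution, by \eqref{RH} and because $\Sigma$ is nondecreasing in time.

Now replace $\bar U$ and $\bar V$ by $0$ outside $J$; the new data lie in $\D(M+1,C\ep)$. Add the inequalities \eqref{key} with weights $1,\ep^{1/3},\ep^{2/3}$. This gives the Lipschitz constant $C+C_M\ep^{1/3}\le2C$.
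\end{proof}

The construction also gives the following properties, where $J$ is an open interval.
\begin{itemize}
\item[(P1)] $\Phi_t$ maps $\D(M,\ep)$ into $\D(CM,C\ep)$, and $\Phi_{t+\tau}=\Phi_t\Phi_\tau$.
\item[(P2)] $\|\Phi_t\bar U-\Phi_t\bar V\|_{L^1(J_t)}\le C_M\|\bar U-\bar V\|_{L^1(J)}$.
\item[(P3)] $\TV(\Phi_t\bar U;J_t)\le C\ep^{-1/2}\TV(\bar U;J)$.
\item[(P4)] A single admissible shock or contact evolves as a traveling wave.
\end{itemize}
For the semigroup identity, note that the proof of Lemma \ref{lem_key} applies equally to an approximation restricted to $t\ge\tau$. For (P3), extend $\bar U|_J$ by constants and use Lemma \ref{lem_ft}(i).

\section{Regularization of rough data: Proof of Theorem \ref{thm_exist}}\label{sec_exist}

\subsection{Decay of sound waves}

\begin{Lemma}\label{lem_decay}
For $\bar U\in\D(M,\ep)$, $t>0$ and any interval $J$,
\[
\TV(\Phi_t\bar U;J)\le C_0\frac{|J|}{t}+C_M\sqrt\ep ,
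\]
where $C_0$ does not depend on $M$.
\end{Lemma}

\begin{proof}
By scaling, take $t=1$. Fix finitely many disjoint intervals $(x_j,x_j')\subset J$. In a front tracking approximation, draw the backward $3$-characteristics $\gamma_j,\gamma_j'$ from their endpoints. The strips between $\gamma_j$ and $\gamma'_j$ do not overlap.

Let $n_j(t)$ be the sum of the signed strengths of the $3$-fronts in the $j$-th strip. The characteristics cross $3$-fronts only at the vertices of new fans. So Lemma \ref{lem_ft}(ii) gives
\[
\sum_j\TV(n_j;[0,1])\le C_M\sqrt\ep .
\]
Let $R_j(t)$ be the total strength of the contacts and non-physical fronts in the strip, plus $\ep$ times that of the acoustic fronts. Then $\sum_jR_j\le C_M\ep+\nu$. Across the strip, $z_3$ changes by $n_j+O(R_j)$, while $S$ and $\ep z_1$ change by $O(R_j)$.

Regard $\tilde\lambda_3$ as a function of $(z_1,S,z_3)$. By Lemma \ref{lem_shift}, $c\le\partial_{z_3}\tilde\lambda_3\le C$ and $\partial_{z_1}\tilde\lambda_3=O(\ep)$. Therefore, if $n_j(1)>0$,
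\[
\frac{d}{dt}\big(X_U(t,\gamma_j')-X_U(t,\gamma_j)\big)\ge c\,n_j(1)-C\TV(n_j)-CR_j-O(\nu).
\]
The difference on the left is nonnegative at $t=0$ and at most $2(x_j'-x_j)$ at $t=1$. Integrating and summing over $j$, we get
\[
\sum_j\big(z_3(1,x_j')-z_3(1,x_j)\big)_+\le C|J|+C_M\sqrt\ep+\sum_jO(\nu).
\]
Let $\nu\to0$ with the intervals fixed, their endpoints being points of convergence. This bounds the positive variation of $z_3$ in the limit. Since $|z_3|\le C\ep$, it also bounds the total variation. The same argument applies to $z_1$, and $\TV S\le C\ep$ by (P1).
\end{proof}

\subsection{Oscillation and entropy production}

\begin{Lemma}\label{lem_osc}
There are constants $c_0>0$ and $C_2\ge1$, independent of $M$, with the following property. Let $\bar U\in\D(M,\ep)$ and $b,\ell,T>0$ satisfy
\[
|\bar w(x)-\bar w(y)|\le b\quad\text{for }|x-y|\le\ell,\qquad bT\le c_0\ell .
\]
Then, on $[0,T]\times\R$, the solution $\Phi_t\bar U$ satisfies
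\begin{gather}
|w(P)-w(P')|\le C_2b\quad\text{for }|P-P'|\le\ell,\label{osc}\\
\|S(t)-\bar S\|_{L^\infty}+\TV(S(t)-\bar S)\le C_Mb^2 .\label{ent}
\end{gather}
\end{Lemma}

\begin{proof}
By scaling, take $T=1$. In a front tracking approximation, let $\omega=\omega(\tau)$ be the supremum of $|w(P)-w(P')|$ over points of $[0,\tau]\times\R$ with $|P-P'|\le\ell$. All one-sided values are allowed. Then
\[
\sigma_*\le C\omega,\qquad|w(P)-w(P')|\le\omega\big(1+|P-P'|/\ell\big)\quad\text{for all }P,P'\in[0,\tau]\times\R.
\]
We show that, for a small constant $c_1$,
\begin{equation}\label{boot}
\omega\le c_1\ell\quad\Longrightarrow\quad\omega\le Cb+O(\nu).
\end{equation}

\textbf{1.} Let $\gamma,\gamma'$ be the backward $3$-characteristics from points $P,P'$ with $|P-P'|\le\ell$. Let $d$ be the maximum of $|\gamma-\gamma'|$ on their common time interval. By Lemma \ref{lem_ft}(iv) and (v),
\[
|\dot\gamma-\dot\gamma'|\le C\omega(1+d/\ell)+C|S(0,\gamma)-S(0,\gamma')|+C_M\ep\omega+O(\nu).
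\]
A given abscissa lies between the two curves for a time at most $Cd$. So the second term has integral at most $C\ep d$. Thus $d\le C\ell+C(c_1+\ep)d+O(\nu)$, and $d\le C\ell$ for small $c_1$ and $\nu$.

\textbf{2.} Let $x_j$ be the jump points of $S(0,\cdot)$, and let $S_-$ be its value near $-\infty$. Put
\[
r=u+h(p,S_-),\qquad g_j(p)=h(p,S(0,x_j+))-h(p,S(0,x_j-)).
\]
Then $\sum_j\|g_j'\|_{L^\infty}\le C\ep$. By Lemma \ref{lem_ft}(iv), $z_3=r+\sum_{x_j<x}g_j(p)$ up to an error $C_M\sigma_*^2+O(\nu)$. With the same error, the sum in \eqref{zchar} may be replaced by the sum of $g_j(p)$ over the lines $x=x_j$ crossed by $\gamma$.

Let $P_j$ be the point of $\gamma$ whose abscissa is closest to $x_j$. It is an endpoint if $\gamma$ does not reach $x_j$. Then \eqref{zchar} becomes
\[
\Big|r(P)-r(P_0)+\sum_j\big(g_j(p(P))-g_j(p(P_j))\big)\Big|\le C_M\ep\omega+O(\nu).
\]
Subtract the corresponding formula for $\gamma'$. Both curves have speed close to $1/2$, so Step 1 gives $|P_0-P_0'|+|P_j-P_j'|\le C\ell$. The acoustic waves in the initial Riemann problems have strength $O(b)$, and hence $|r(P_0)-r(P_0')|\le Cb$. We conclude that
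\[
|r(P)-r(P')|\le Cb+C_M\ep\omega+O(\nu).
\]
The $1$-characteristics give the same bound for $u-h(p,S_-)$. Hence $\omega\le Cb+C_M\ep\omega+O(\nu)$, which proves \eqref{boot}.

\textbf{3.} We have $\omega(0+)\le Cb$. The new values of $w$ at an interaction differ from the old ones by at most $C\sigma_*+O(\nu)$. Thus $\omega(\tau+)\le C\omega(\tau-)+O(\nu)$ for every $\tau$. If $c_0$ is small compared with $c_1$, then \eqref{boot} shows that $\omega$ never reaches $c_1\ell$. Therefore $\omega$ and $\sigma_*$ are at most $Cb+O(\nu)$ on $[0,1]$. Letting $\nu\to0$ gives \eqref{osc}, and Lemma \ref{lem_ft}(iv) gives \eqref{ent}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_exist}}
We may assume that $s<1$ and $\alpha<1$. Put $(q,\kappa_0)=(2,s-\frac12)$ if $\X=H^s$, and $(q,\kappa_0)=(\infty,\alpha)$ if $\X=C^\alpha$.

Let $K\ge2$ be an integer. For $k\le0$, put $t_k=K^k$, and let $\G_k$ be the family of intervals $[jt_k,(j+1)t_k]$, $j\in\mathbb Z$. Write $nI$ for the interval with the same center as $I$ and $n$ times its length. Then
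\begin{equation}\label{Morrey}
\big\|\osc(w_0;5I)\big\|_{\ell^q(\G_k)}\le C\delta\,t_k^{\kappa_0}.
\end{equation}
For $C^\alpha$ this is clear. For $H^s$, square and sum the inequality $\osc(w_0;J)\le C|J|^{s-1/2}[w_0]_{H^s(J)}$, where $[\,\cdot\,]_{H^s(J)}$ is the Gagliardo seminorm.

The constants are chosen in the following order. First $M_0=2C_0+1$. Then $K$ is chosen as required in Steps 2 and 3, and $M_1=5KM_0$. Then $\ep$ is small in terms of $M_1$. Finally $\delta_0$ is small in terms of all of these.

\medskip
\textbf{1. The induction.} Replace $w_0$ by a mollification equal to $w_*$ outside $[-2,2]$. This does not increase $\delta$. Choose $k_0<0$ so that $\TV(U_0;J)\le M_0$ whenever $|J|\le t_{k_0}$, and put $U(t)=U_0$ for $t\le t_{k_0}$. For $k_0\le k\le0$ we construct $U$ up to time $t_k$, with
\begin{equation}\label{H}
\|U(t_k)\|_{L^\infty}+\TV S(t_k)\le\ep,\qquad\TV(U(t_k);J)\le M_0\quad\text{for }|J|\le t_k .
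\end{equation}

Assume this up to level $k-1$. For $I\in\G_k$, restrict $U(t_{k-1})$ to $5I$ and extend it by constants. The result lies in $\D(M_1,\ep)$, and its evolution under $\Phi$ defines $U$ on $[t_{k-1},t_k]\times3I$. By (P2), these definitions agree on overlaps. By (P1), $\TV(U(t);3I)\le CM_1$. Since $t_k-t_{k-1}\ge t_k/2$, Lemma \ref{lem_decay} gives the second bound in \eqref{H}. The first is proved in the next two steps.

\medskip
\textbf{2. The amplitude.} Let $\rho_k(I)$ be the supremum of $|w(t,x)-w_0(x)|$ on $[0,t_k]\times I$. Put $b_k(I)=\osc(w(t_{k-1});5I)$, and let $\rho^*(I)$ be the largest value of $\rho_{k-1}(I')$ with $I'\in\G_{k-1}$ and $I'\subset5I$. Then
\[
b_k(I)\le\osc(w_0;5I)+2\rho^*(I).
\]
Since $b_k(I)\le C\ep\le c_0$, Lemma \ref{lem_osc} applies with $\ell=t_k$. It gives $\rho_k(I)\le\rho^*(I)+C_2b_k(I)$. Each $I'$ lies in five of the intervals $5I$, so \eqref{Morrey} yields
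\[
\|\rho_k\|_{\ell^q}\le C\delta\,t_k^{\kappa_0}+C_3\|\rho_{k-1}\|_{\ell^q}.
\]
Here $C$ and $C_3$ do not depend on $K$. We require $K^{\kappa_0}\ge2C_3$. Since $\rho_{k_0}=0$, we obtain
\begin{equation}\label{rho}
\|\rho_k\|_{\ell^q}+\|b_k\|_{\ell^q}\le C\delta\,t_k^{\kappa_0}.
\end{equation}

\textbf{3. The entropy.} We claim that, for some $\kappa_1>0$ and all $t\in[t_{k-1},t_k]$,
\begin{equation}\label{Sstep}
\|S(t)-S(t_{k-1})\|_{L^\infty}+\TV\big(S(t)-S(t_{k-1})\big)\le C_{M_1}\delta^2t_k^{\kappa_1}.
\end{equation}
If $\X=H^s$, we sum \eqref{ent} over $I\in\G_k$ and use \eqref{rho}. This gives \eqref{Sstep} with $\kappa_1=2s-1$.

If $\X=C^\alpha$, we use a length much shorter than $t_k$. Put $\kappa_1=(3\alpha-1)/2>0$, and require $K^{\kappa_1}\ge C_2$. Let $j=\lfloor3k/2\rfloor-1\le k-1$ and $\ell=t_j$, so that
\[
K^{-2}t_k^{3/2}\le\ell\le t_k^{3/2}.
\]
At time $t_j$, the oscillation of $w$ on intervals of length $\ell$ is at most $C\delta\ell^\alpha$. This follows from \eqref{rho} if $j>k_0$, and is immediate otherwise.

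We apply \eqref{osc} with this $\ell$ in each time step from $t_j$ to $t_k$. Each application multiplies the bound by $C_2$, so all the bounds obtained are at most
\[
b:=C\delta\,\ell^\alpha(t_k/\ell)^{\kappa_1}\le C_{M_1}\delta\,t_k^{(1+\kappa_1)/2}.
\]
The applications are legitimate, because $bt_k\le C_{M_1}\delta\,t_k^{3/2}\le c_0\ell$ for small $\delta_0$. By \eqref{ent}, each $I\in\G_k$ contributes at most $C_{M_1}\delta^2t_k^{1+\kappa_1}$ to \eqref{Sstep}. The solution vanishes outside $[-3,3]$, so at most $C/t_k$ intervals contribute. This proves \eqref{Sstep}.

Summing \eqref{Sstep} over the levels and using \eqref{rho}, we get, with $\kappa=\min(\kappa_0,\kappa_1)$,
\begin{equation}\label{rate}
\|U(t)-U_0\|_{L^\infty}+\TV(S(t)-S_0)\le C_{M_1}\delta\,t^\kappa,\qquad t\le t_k .
\end{equation}
For small $\delta_0$ this gives the first bound in \eqref{H}, and the induction is complete.

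\medskip
\textbf{4. Conclusion.} At $t=1$ we have $U(1)\in\D(M_1,C_{M_1}\delta)$. Put $U(t)=\Phi_{t-1}U(1)$ for $t\ge1$. By (P1) and \eqref{rate}, the bounds \eqref{a}--\eqref{c} hold for all times with $M=CM_1$. The constants do not depend on $\delta$, on $k_0$ or on the mollification.

Let the mollification parameter tend to $0$ and $k_0\to-\infty$. By \eqref{b} and the equation, the functions $U$ have uniformly bounded variation in $x$ and are uniformly Lipschitz in $t$ with values in $L^1_{\rm loc}$, locally in $t>0$. Helly's theorem gives a subsequence that converges for every $t>0$. The limit is an entropy solution satisfying \eqref{a}--\eqref{c}, and it takes the initial data by \eqref{c}. After reducing $\delta_0$, uniqueness follows from Theorem \ref{thm_unique}, which is proved next. \qed

\section{Metric for general weak solutions}\label{sec_unique}

\subsection{Identification with the flow}
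We need a local form, with large variation, of the uniqueness theorem of \cite{BD}. The proof follows that paper.

\begin{Lemma}\label{lem_id}
Let $U$ be an entropy solution on a trapezoid with sections $J_t$, $0\le t\le T$. Let $\hat U(t)$ be its extension by $0$, and suppose that $\hat U(t)\in\D(M,\ep)$ for all $t$. Then $U(T)=\Phi_T\hat U(0)$ on $J_T$.
\end{Lemma}

\begin{proof}
By the equation, $t\mapsto\hat U(t)$ is Lipschitz in $L^1$. By (P1) and (P2), $t\mapsto\Phi_{T-t}\hat U(t)$ is Lipschitz in $L^1(J_T)$. It is constant provided that, for almost every $t$,
\begin{equation}\label{oh}
\|U(t+\tau)-\Phi_\tau\hat U(t)\|_{L^1(J_{t+\tau})}=o(\tau)\qquad\text{as }\tau\downarrow0 .
\end{equation}

\textbf{1.} The function $U$ has bounded variation in $(t,x)$. We use the structure theorem for such solutions \cite[Sections 1.7--1.8]{D}. Outside a null set of times, every point is a point of approximate continuity or of approximate jump. The jump points lie on countably many Lipschitz curves $x=y(t)$, and the Rankine--Hugoniot conditions allow us to take $|\dot y|\le1$. The jumps are small and satisfy the entropy inequality, so they are admissible shocks or contacts.

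Add to these curves the rational vertical lines and the two sides of the trapezoid. For each pair of curves, the variation of $U(t)$ strictly between them is a bounded measurable function of $t$. Fix a non-exceptional time $t$ that is a Lebesgue point of all these functions. Given $\eta>0$, partition $J_t$ by points $y_0<\dots<y_n$ lying on the curves, so that
\[
V_i:=\TV(U(t);(y_{i-1},y_i))\le\eta .
\]

\textbf{2.} At an interior point $y_i$, the blow-ups of $U$ converge to a constant or to a single admissible wave. They are uniformly Lipschitz in time with values in $L^1_{\rm loc}$, so they converge on every time slice. By (P2) and (P4), the blow-ups of $\Phi_\tau\hat U(t)$ have the same limit. Thus the intervals $|x-y_i|\le\tau$ contribute $o(\tau)$ to \eqref{oh}.

\textbf{3.} Let $I=(y_{i-1},y_i)$, and let $U^0$ be a value of $U(t)$ on $I$. Let $Z$ solve $Z_\tau+Df(U^0)Z_x=0$ with data $\hat U(t)$. Duhamel's formula gives
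\[
\|U(t+\tau)-Z(\tau)\|_{L^1(I_\tau)}\le C\int_0^\tau\sup_{I_{\tau'}}|U(t+\tau')-U^0|\ \TV(U(t+\tau');I_{\tau'})\,d\tau' .
\]
By continuity in $L^1$, the supremum is at most $\TV(U(t+\tau');I_{\tau'})+V_i+o(1)$. The interval $I_{\tau'}$ lies between the two chosen curves. By the Lebesgue property, the right side is therefore at most $C\tau V_i^2+o(\tau)$. By (P3), the same bound holds for $\Phi_\tau\hat U(t)$, with $C/\ep$ in place of $C$.

Summing over $i$, the left side of \eqref{oh} is at most $C\ep^{-1}M\eta\,\tau+o(\tau)$. Since $\eta$ is arbitrary, \eqref{oh} follows.
\end{proof}

\subsection{Comparison with the $L^1$ metric: Proof of Theorem \ref{thm_unique}}
By \eqref{metric}, $d_J$ is increasing in $J$ and subadditive when $J$ is partitioned into intervals. Moreover,
\begin{equation}\label{comp}
\ep^{2/3}\|U-V\|_{L^1(J)}\le d_J(U,V)\le C\|U-V\|_{L^1(J)} .
\end{equation}

Fix $t>0$ and an integer $K\ge2$. For $k\le0$, put $t_k=K^kt$, and let $\G_k$ be the corresponding grid of intervals of length $t_k$. Define
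\[
D_k=\sum_{I\in\G_k}d_{I\cap\Delta_{t_k}}\big(U(t_k),V(t_k)\big).
\]
The backward trapezoid from $I\cap\Delta_{t_k}$ to time $t_{k-1}$ has its base in $3I\cap\Delta_{t_{k-1}}$. On its sections, the zero extensions of $U$ and $V$ lie in $\D(CKM+1,C\ep)$. If $\ep$ is small in terms of $KM$, then Lemma \ref{lem_id} and Theorem \ref{thm_Lip} apply there. By subadditivity,
\[
D_k\le C_4D_{k-1},
\]
where $C_4$ does not depend on $K$. We choose $K$ so that $C_4\le K^{(1-\theta)\kappa}$, and then fix $\ep$.

Put $d_0=\|U_0-V_0\|_{L^1(\Delta_0)}$. We iterate the last inequality and use \eqref{comp} at the first and last levels only. For every $k\le0$, this gives
\[
\|U(t)-V(t)\|_{L^1(\Delta_t)}\le C\ep^{-2/3}\Big(\frac t{t_k}\Big)^{(1-\theta)\kappa}\big(d_0+2At_k^\kappa\big).
\]
If $d_0=0$, let $k\to-\infty$. Otherwise take the largest $k\le0$ with $t_k^\kappa\le d_0$. Then either $k=0$, or $t_k^\kappa>K^{-\kappa}d_0$. Since $t\le R$ and $d_0\le CR$, the right side is at most a constant times $d_0^\theta$ in both cases. \qed

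\section{Application to large data}

The spaces $\X$ are subcritical, so every datum is small at small scales. This removes the smallness assumption for short times.

\begin{Corollary}\label{cor}
Let $U_0$ be continuous, with values in the set of states where our assumptions on $e$ hold. Suppose that $U_0$ is periodic, or constant near each of $\pm\infty$, and that $w_0\in\X_{\rm loc}$ and $S_0\in BV_{\rm loc}$. Then \eqref{Euler} has an entropy solution on some strip $[0,T]\times\R$ that satisfies \eqref{b} and \eqref{c} locally in $x$, with some constants. Any two such solutions coincide for small times.
\end{Corollary}

\begin{proof}
Consider two such solutions near a point $(0,x_1)$, and take $U_*=U_0(x_1)$. The functions $U_0$ and $x\mapsto\TV(S_0;[x_1,x])$ are continuous. By \eqref{c}, the hypotheses of Theorem \ref{thm_unique} therefore hold on a small triangle around $(0,x_1)$, and the two solutions agree there. Compactness gives the uniqueness statement.

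For existence, we may again assume $s<1$ and $\alpha<1$. Fix $x_0$, and let $\chi$ be a smooth cutoff supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Consider the data
\[
(w_0,S_0)(x_0)+\chi(x)\big((w_0,S_0)(x_0+rx)-(w_0,S_0)(x_0)\big).
\]
Their size $\delta$ is $O(r^{\kappa_0})+O(\TV(S_0;[x_0-r,x_0+r]))$, which tends to $0$ with $r$. Theorem \ref{thm_exist} and scaling give a solution whose data agree with $U_0$ near $x_0$. By the first paragraph, these local solutions agree on their overlaps near $t=0$. A finite covering yields a solution on a strip.
\end{proof}

For example, the corollary applies almost surely when the velocity and the logarithm of the pressure of a polytropic gas are periodic Brownian bridges and the entropy is constant. These data have infinite variation on every interval.

\begin{Remark}
The entropy is required to have bounded variation throughout, and uniqueness is proved only within the class of Theorem \ref{thm_unique}. The example in the introduction suggests that the entropy need not remain of bounded variation when $\alpha<1/3$, but we do not prove that this exponent is optimal.
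\end{Remark}

\end{document}
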